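# Minimax Rounds of Communication for Distributed Estimation and Inference Under High Dimensionality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine what each round of communication is worth in distributed sparse linear regression. There are $k$ machines with $n$ observations each, $N=nk$, $d$ covariates and $s$ nonzero coefficients. Suppose that $d$ is a sufficiently large power of $N$, that each worker can send a $d$-vector, and that the workers together send at most $dn^{1-\varepsilon}$ bits per round. Then the minimax squared error over all $\tau$-round protocols is of order
$$\frac{s\log d}{N}+\Big(\frac{s\log d}{n}\Big)^{\tau+1}.$$
The minimax length of simultaneous confidence intervals for a small group of coefficients is the parametric length plus the same quantity. For any polynomial number of machines in this regime, we find the threshold on $\tau$ at which the pooled estimation rate becomes attainable. The lower bounds hold for i.i.d. Gaussian data, arbitrary messages and unlimited computation. They rest on a chain of hidden sparse correlations, of which a protocol can uncover only one link per round.

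## 1. Introduction

When a dataset is spread over a master node and many workers, every exchange of messages carries a fixed delay. Statistical methods for this architecture are therefore judged by the number of rounds they need to match an analysis of the pooled data. Messages are usually limited to about the size of one gradient.

Sparse linear regression is the standard test case. Averaging de-biased Lasso estimators takes one round and attains the pooled rate if $n\gtrsim ks^2\log d$ (Lee et al., 2017; see also Battey et al., 2018). The surrogate likelihood iteration of Wang et al. (2017) and Jordan et al. (2019) allows more machines. Its squared error bound after $\tau$ rounds is $s\log d/N+(s\log d/n)(s^2\log d/n)^\tau$. Yu, Chao and Cheng (2021) build bootstrap confidence regions on this iteration. They give a number of rounds $\tau_{\min}$ that is sufficient for validity, and leave open whether it can be improved in the minimax sense.

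The available lower bounds do not say how many rounds these tasks need. Those of Zhang et al. (2013) and Braverman et al. (2016) count bits, and one gradient per worker already meets them. The multi-round bounds of Arjevani and Shamir (2015) concern worst-case local objectives and a restricted class of algorithms. Dagan and Feldman (2020) and Acharya et al. (2022) separate interactive from non-interactive protocols in other problems, and Joseph et al. (2020) separate successive rounds under local privacy. With i.i.d. data the difficulty is that every machine samples from the whole distribution, so no part of the problem can be withheld from it.

In this paper we prove round-by-round lower bounds against all protocols, and we match them. The surrogate iteration, with smaller penalties than in earlier analyses, is minimax optimal after every fixed number of rounds. A de-biasing step that uses no further communication gives optimal confidence intervals. One consequence is that root-$N$ inference on a single coefficient can require arbitrarily many rounds, even when the design is well conditioned and has a sparse precision matrix.

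The hard instance combines three known ideas:

- pointer chasing (Nisan and Wigderson, 1993);
- the tridiagonal quadratics used by Arjevani and Shamir (2015);
- the device of Cai and Guo (2017), in which the response and one covariate are both correlated with a hidden sparse vector.

The closest lower bounds for hidden correlations are those of Shamir (2014), Dagan and Shamir (2018) and Garg et al. (2026), which treat one planted structure. Bounding the Fisher information of a message by a conditional mean follows Barnes et al. (2020). Our main new step is a uniform law of large numbers for products of local likelihood ratios. It shows that the next link stays hidden however the messages are chosen.

The lower bounds require $d\ge s^3k^2N^2$, an exponent that we have not optimized. For intervals covering all $d$ coefficients at once, we obtain a necessary number of rounds but do not claim that it is sufficient.

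Section 2 describes the framework and the procedure, Section 3 states the results, and Section 4 concludes. The hard instance is in the Appendix, and the proofs are in the Supplementary Material.

**Notations.** The letters $c,C$ denote positive absolute constants whose values may change. We write $a\wedge b$ and $a\vee b$ for the minimum and maximum, and $a_+=a\vee0$. The Euclidean and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$. The standard Gaussian measure, in any dimension, is $\gamma$.

## 2. Distributed Estimation and Inference in $\tau$ Rounds

### 2.1 The Model and the Protocols

Machine $j$ holds a sample $Z_j$ of size $n$, and machine 1 is the master. All $N$ observations are i.i.d. from $y=x^\top\theta^*+e$, with the following assumptions.

- **(A1)** $x\sim\mathcal N(0,\Sigma)$, where $\Sigma$ is unknown with eigenvalues in $[1/2,2]$.
- **(A2)** $e\sim\mathcal N(0,\sigma^2)$ is independent of $x$, where $\sigma\in[1/2,1]$ is unknown.
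- **(A3)** $\|\theta^*\|\le1$. The vector $\theta^*$ and each row of $\Theta=\Sigma^{-1}$ have at most $s$ nonzero entries.

In each round of a protocol, the master sends messages of unlimited length, and then every worker replies with $b$ bits. After $\tau$ rounds the master gives the output. Machines may share randomness, remember everything, reuse their data and compute any measurable function.

### 2.2 Minimax Risks

Let $\mathcal E_\tau$ be the infimum of all $E$ for which some $\tau$-round protocol achieves $\|\widehat\theta-\theta^*\|^2\le E$ with probability at least $0.9$, under every law satisfying (A1)–(A3).

Fix a nonempty group $\mathcal J\subseteq\{1,\dots,d\}$. Let $\mathcal W_\tau$ be the infimum of all $W$ for which some $\tau$-round protocol outputs intervals with the following property. Under every such law, with probability at least $0.9$, they have length at most $W$ and cover $\theta^*_l$ for all $l\in\mathcal J$.

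### 2.3 The Procedure

The master sets aside $\lfloor n/2\rfloor$ of its rows, with sample covariance $\widehat\Sigma_0$. Let $\widehat\Sigma_1$ be the sample covariance of its other rows. Let $\widehat\Sigma$ be that of all rows, on all machines, that were not set aside.

Workers may forward some rows in the first round, as in pilot sampling (Pan et al., 2022). Let $\widetilde\Sigma$ be the sample covariance of the forwarded rows together with those of $\widehat\Sigma_1$, and let $\widetilde m$ be their total number.

We estimate several targets $\beta^*$ in parallel. For $\beta^*=\theta^*$, let $\widehat g$ and $\widehat g_1$ be the averages of $xy$ over the rows of $\widehat\Sigma$ and $\widehat\Sigma_1$. For $\beta^*=\Theta\mathbf e_l$ with $l\in\mathcal J$, let $\widehat g=\widehat g_1=\mathbf e_l$. With a large constant $C$, put
$$v_0=C\Big(1\wedge\sqrt{\tfrac{s\log d}{n}}\Big),\qquad v_t=C\Big(\sqrt{\tfrac{s\log d}{N}}+v_{t-1}\sqrt{\tfrac{s\log d}{\widetilde m}}\Big).$$

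**Algorithm 1.**

1. For each target, let $\beta^{(0)}$ minimize $\frac12\beta^\top\widehat\Sigma_1\beta-\widehat g_1^\top\beta+2v_0\|\beta\|_1/\sqrt s$. If $n<Cs\log d$, take $\beta^{(0)}=0$ instead.

2. In round $t=1,\dots,\tau$, broadcast $\beta^{(t-1)}$, collect the local gradients, and let $\beta^{(t)}$ minimize
$$\tfrac12(\beta-\beta^{(t-1)})^\top\widetilde\Sigma(\beta-\beta^{(t-1)})+(\widehat\Sigma\beta^{(t-1)}-\widehat g)^\top\beta+2v_t\|\beta\|_1/\sqrt s .$$

3. Write $\theta^{(t)}$ and $w^{(t)}$ for the iterates with targets $\theta^*$ and $\Theta\mathbf e_l$, and $\Delta\theta,\Delta w$ for their last increments. With $\widehat g$ the average of $xy$, set
$$\check\theta_l=\theta^{(\tau)}_l-w^{(\tau)\top}(\widehat\Sigma\theta^{(\tau-1)}-\widehat g)-(\widehat\Sigma w^{(\tau-1)})^\top\Delta\theta-\Delta w^\top\widehat\Sigma_0\Delta\theta .$$

Step 2 is the iteration of Wang et al. (2017) and Jordan et al. (2019). Step 3 approximates the de-biased estimator of Zhang and Zhang (2014) and van de Geer et al. (2014) at the final iterates, using only quantities that the master already has.

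## 3. Theoretical Analysis

### 3.1 An Overview

Write $n=d^{\gamma_n}$, $k=d^{\gamma_k}$ and $s=d^{\gamma_s}$, and first suppose $\gamma_s<\gamma_n$. In our regime, the pooled estimation rate is attainable when $\tau$ is above
$$\frac{\gamma_k}{(\gamma_n\vee\gamma_k)-\gamma_s},$$
and unattainable when $\tau$ is below it. The earlier guarantee was $\tau>\gamma_k/(\gamma_n-2\gamma_s)$, under the condition $\gamma_n>2\gamma_s$. In particular, the limit for one round is $k\approx n/s$. When $s$ exceeds both $n$ and $k$ by a power of $d$, order $\log d$ rounds are necessary and sufficient.

Section 3.2 states these results. They follow from the finite-sample bounds in Section 3.3.

### 3.2 Minimax Rates and Numbers of Rounds

**Theorem 1 (minimax rates).** Fix $\tau\ge1$ and $\varepsilon\in(0,1)$. Suppose
$$s^3k^2N^2\le d\le N^{1/\varepsilon},\qquad 2(\tau+1)\le s\le \frac{cn}{\log d},\qquad C|\mathcal J|\,d\log d\le b\le \frac{dn^{1-\varepsilon}}{k}.$$
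Then for large $N$, with implied constants depending only on $\tau$ and $\varepsilon$,
$$\mathcal E_\tau\asymp\frac{s\log d}{N}+\Big(\frac{s\log d}{n}\Big)^{\tau+1},$$
$$\mathcal W_\tau\asymp\sqrt{\frac{\log(2|\mathcal J|)}{N}}+\frac{s\log d}{N}+\Big(\frac{s\log d}{n}\Big)^{\tau+1}.$$
Algorithm 1 attains both rates without forwarding any rows.

The next result also allows more machines than local observations.

**Theorem 2 (number of rounds).** Let $n\asymp d^{\gamma_n}$, $k\asymp d^{\gamma_k}$ and $s\asymp d^{\gamma_s}$, with positive exponents satisfying $3\gamma_s+2\gamma_n+4\gamma_k<1$ and $\gamma_s<\gamma_n+\gamma_k$. Let $|\mathcal J|$ be fixed, and let $C|\mathcal J|d\log d\le b\le d^{1+o(1)}$.

(a) If $\gamma_s<\gamma_n\vee\gamma_k$, then for fixed $\tau\ge1$,
$$\mathcal E_\tau=d^{o(1)}\Big\{\frac sN+\Big(1\wedge\frac sn\Big)\Big(\frac{s}{n\vee k}\Big)^\tau\Big\}.$$
Put
$$\tau_*=\frac{\gamma_k-(\gamma_s-\gamma_n)_+}{(\gamma_n\vee\gamma_k)-\gamma_s}.$$
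If $\tau>\tau_*$, then $\mathcal E_\tau\asymp s\log d/N$. If $\tau<\tau_*$, then $\mathcal E_\tau$ exceeds this by a positive power of $d$.

(b) If $\gamma_s>\gamma_n\vee\gamma_k$, then order $\log d$ rounds are necessary and sufficient for $\mathcal E_\tau\lesssim s\log d/N$.

(c) Suppose $\gamma_k<\gamma_n$ and $2\gamma_s<\gamma_n+\gamma_k$, and fix $\tau\ge1$. Then $\mathcal W_\tau\asymp N^{-1/2}$ if
$$\tau+1>\frac{\gamma_n+\gamma_k}{2(\gamma_n-\gamma_s)}.$$
Under the reverse strict inequality, $\sqrt N\,\mathcal W_\tau$ grows as a power of $d$.

**Remark 1.** Take $k=n^{0.9}$ and $s=n^{0.9}$, with $d$ a large power of $n$. Root-$N$ intervals for one coefficient exist for the pooled data. By (c), a distributed protocol needs exactly nine rounds to produce them.

### 3.3 Finite-Sample Bounds

**Theorem 3 (lower bound).** Let $\tau\ge0$ and $T=\tau+1$. Suppose $N\ge C$, $n\ge\log N$, $b\ge d$, $2T\le s\le N$ and $d\ge s^3k^2N^2$. For any $\Lambda\in[1,\frac1{24}\log N]$, put
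$$m_\Lambda=n+e^{3\Lambda}\frac{kb}{d},\qquad \psi(z)=\frac{\Lambda}{\log N}\wedge\frac{\Lambda^2s}{T^5z\log N}.$$
Then
$$\mathcal E_\tau\wedge\mathcal W_\tau\ge c^{T}\psi(n)\,\psi(m_\Lambda)^\tau .$$

The quantity $n+kb/d$ is, up to a logarithm, the number of rows that the master could hold after one round. The theorem says that no other use of the bits gives a substantially better preconditioner.

**Theorem 4 (upper bound).** Suppose that $d\ge N$ is large and $\widetilde m\ge Cs\log d$. Algorithm 1 can be run with $O(d\log d)$ bits per gradient or forwarded row. With probability at least $0.9$,
$$\|\theta^{(\tau)}-\theta^*\|^2\le C\frac{s\log d}{N}+C\Big(1\wedge\frac{s\log d}{n}\Big)\Big(\frac{Cs\log d}{\widetilde m}\Big)^\tau .$$
If also $\tau\ge1$, $n\ge Cs\log d$ and $k\log(2|\mathcal J|)\le n$, then with probability at least $0.9$,
$$\max_{l\in\mathcal J}|\check\theta_l-\theta^*_l|\le C_\tau\Big\{\sqrt{\frac{\log(2|\mathcal J|)}{N}}+\frac{s\log d}{N}+\Big(\frac{s\log d}{n}\Big)^{\tau+1}\Big\}.$$

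**Remark 2.** Let $\mathcal J=\{1,\dots,d\}$, as in Yu, Chao and Cheng (2021). Taking the point of each interval nearest to zero shows that $\mathcal E_\tau\le s\mathcal W_\tau^2$. For the exponents of Theorem 2(a) and $b=d^{1+o(1)}$, simultaneous intervals of the oracle length $\sqrt{\log d/N}$ therefore need $\tau\ge\tau_*$, whatever the method.

**Remark 3.** Some lower bound on $d$ is needed. If $n$ is much larger than $d$, one can average the local least squares estimators and threshold the result. This attains the pooled rate in one round.

## 4. Conclusion

In the regime of Theorem 1, a round of communication multiplies the excess squared error by order $s\log d/n$, and no protocol does better. It remains open to find the smallest dimension for which this holds, and to prove matching bounds for generalized linear models.

## Appendix A. The Hidden Chain

Assume the conditions of Theorem 3. Put $r=\lfloor(s-1)/T\rfloor$ and $D=\lfloor(d-1)/(Tr)\rfloor$. Then
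$$\frac{s}{2T}\le r\le\frac sT,\qquad D\ge s^2k^2N^2,\qquad rD\ge\frac{d}{2T}.\tag{1}$$

From covariates $2,\dots,d$ select $T$ disjoint *blocks*, each made of $r$ *pools* of $D$ coordinates. Unselected covariates are independent $\mathcal N(0,1)$. Choose one coordinate from every pool, uniformly and independently. Let $u_t\in\mathbb R^{rD}$ equal $r^{-1/2}$ at the chosen coordinates of block $t$, and zero elsewhere.

Under $P_0$, let $\xi_0,\xi',W'\in\mathbb R^N$ and $A^{(t)},B^{(t)}\in\mathbb R^{N\times rD}$, $1\le t\le T$, have i.i.d. $\mathcal N(0,1)$ entries, independent of the $u_t$. Put $W=(\xi_0+\xi')/\sqrt2$. The responses, the first covariate and block $t$ are
$$y=\frac{W+W'}{\sqrt2},\qquad X_1=\frac{W-W'}{\sqrt2},\qquad X^{(t)}=\frac{A^{(t)}+B^{(t)}}{\sqrt2}.$$

For $\alpha\in(0,1)$, $\beta=\sqrt{1-\alpha^2}$ and $\zeta,a\in\mathbb R^q$, define Mehler's kernel
$$L_\alpha(\zeta,a)=\beta^{-q}\exp\frac{2\alpha\langle\zeta,a\rangle-\alpha^2\|\zeta\|^2-\alpha^2\|a\|^2}{2\beta^2}.$$
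It is symmetric and factorizes over coordinates. As a function of $a$, it is the density of $\mathcal N(\alpha\zeta,\beta^2I)$ with respect to $\gamma$.

With a small absolute constant $c_1$, set $\lambda_1^2=c_1\psi(n)$ and $\lambda_t^2=c_1\psi(m_\Lambda)$ for $t\ge2$, so that $\lambda_t\le1/4$. Put $\mu_0=1$ and $\mu_t=\sqrt{1-\lambda_t^2}$. Define recursively
$$\frac{dP_t}{dP_{t-1}}=L_{\lambda_t}(\xi_{t-1},A^{(t)}u_t),\qquad \xi_t=\frac{A^{(t)}u_t-\lambda_t\xi_{t-1}}{\mu_t}.\tag{2}$$

Thus $P_t$ has $t$ active links. Under $P_t$ and given the $u$'s, the following are independent and standard Gaussian: $\xi_0,\dots,\xi_t$, the parts of $A^{(1)},\dots,A^{(t)}$ orthogonal to $u_1,\dots,u_t$, and all the remaining arrays. The vectors $u_{t+1},\dots,u_T$ are independent of everything else.

# Supplementary Material

## 1. Proofs of Main Results

**Proof of Theorem 1.** The conditions on $b$ give $k|\mathcal J|\le n$, so Theorem 4 yields the upper bounds.

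For the lower bounds, apply Theorem 3 with $\Lambda=\varepsilon\log N/24$. Since $N\le n^2$, we have $m_\Lambda\le2n$. Since $\log N\asymp\log d$, this gives the term $(s\log d/n)^{\tau+1}$.

Every protocol can be simulated by one machine holding all $N$ rows. Theorem 3 for that machine, with $\tau=0$, gives the term $s\log d/N$ for both risks.

For the remaining term take $\Sigma=I$ and $\sigma=1$. Compare $\theta^*=0$ with the uniform mixture of $\theta^*=\vartheta\mathbf e_l$ over $l\in\mathcal J$, where $\vartheta^2=c\log(2|\mathcal J|)/N$. The $\chi^2$ divergence of the pooled data is at most
$$\frac{(1-2\vartheta^2)^{-N/2}-1}{|\mathcal J|}+(1-\vartheta^4)^{-N/2}-1\le\frac14 ,$$
so the total variation distance is at most $1/4$. Under $\theta^*=0$, some interval therefore contains $\vartheta$ with probability at least $0.65$. Hence $\mathcal W_\tau\ge\vartheta$. ∎

**Proof of Theorem 2.** The bound $\mathcal E_\tau\gtrsim s\log d/N$ follows as above. For (a), use Theorem 3 with $\Lambda=1$, and Theorem 4 with one forwarded row per worker. Part (c) follows from Theorem 1.

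For the lower bound in (b), take $\Lambda=\varepsilon'\log N$ with $\varepsilon'$ so small that $s/m_\Lambda$ is at least a positive power of $d$. For $\tau\le\log d$, both $\psi(n)$ and $\psi(m_\Lambda)$ then equal $\varepsilon'$. So $\mathcal E_\tau\ge(c\varepsilon')^{\tau+1}$, and the pooled rate forces $\tau\gtrsim\log d$.

For the upper bound use iterative hard thresholding (Jain et al., 2014), started at zero. Given $\beta$, put $z=\beta-0.8(\widehat\Sigma\beta-\widehat g)$. Let $\beta^+$ keep the $101s$ entries of $z$ that are largest in absolute value. Call their index set $S'$, and let $S$ be the support of $\theta^*$. Since $|S'\setminus S|\ge100s$, we have $\|z_{S\setminus S'}\|\le0.1\|z_{S'\setminus S}\|$. Therefore
$$\|\beta^+-\theta^*\|\le1.1\,\|(z-\theta^*)_{S\cup S'}\|.$$
With probability $1-o(1)$, all principal submatrices of $I-0.8\widehat\Sigma$ of order $203s$ have norm at most $0.65$, and $\|\widehat g-\widehat\Sigma\theta^*\|_\infty\le C\sqrt{\log d/N}$. On this event,
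$$\|\beta^+-\theta^*\|\le0.72\|\beta-\theta^*\|+C\sqrt{s\log d/N},$$
so $O(\log d)$ rounds suffice. Messages are rounded as in the proof of Theorem 4. ∎

**Proof of Theorem 3.** We may assume $1\in\mathcal J$. Under $P_t$ and given the $u$'s, the rows are i.i.d. Gaussian. In one row, the vector $(W,X^{(1)}u_1,\dots,X^{(t)}u_t)$ has a tridiagonal covariance matrix $\Gamma_t$, indexed by $0,\dots,t$. Its diagonal entries are one, and its off-diagonal entries are $\rho_i=\lambda_i\mu_{i-1}/2\le1/8$ for $1\le i\le t$. All orthogonal directions are independent and standard Gaussian. So the covariance of $(y,x)$ has eigenvalues in $[3/4,5/4]$.

Put $\Omega^t=\Gamma_t^{-1}$, so that $1\le\Omega^t_{00}\le4/3$. Reading the regression from the precision matrix of $(y,x)$ gives
$$\sigma^2=\frac{2}{\Omega^t_{00}+1},\qquad\theta^*_1=\frac{2}{\Omega^t_{00}+1}-1,\qquad\theta^*_{\text{block }i}=-\frac{\sqrt2\,\Omega^t_{0i}}{\Omega^t_{00}+1}\,u_i\quad(i\le t).$$
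All other coefficients vanish. The matrix $\Sigma$ is the identity outside at most $1+Tr\le s$ coordinates, and $\|\theta^*\|^2\le\frac43(1-\sigma^2)\le1$. Thus (A1)–(A3) hold.

Let $\rho=\rho_1\cdots\rho_T$. Cramer's rule and Hadamard's inequality give $|\Omega^T_{0T}|=\rho/\det\Gamma_T\ge\rho$. The Schur complement formula gives
$$\Omega^T_{00}-\Omega^{\tau}_{00}=(\Omega^T_{0T})^2/\Omega^T_{TT}\ge\tfrac34\rho^2 .$$
So block $T$ of $\theta^*$ is zero under $P_\tau$ and has norm at least $0.6\rho$ under $P_T$. The two values of $\theta_1^*$ do not depend on the $u$'s and differ by at least $\rho^2/4$.

By Lemma 1, applied to each value of the random seed, the laws of the output under $P_\tau$ and $P_T$ are within $1/4$ in total variation. If $\mathcal E_\tau<0.09\rho^2$ or $\mathcal W_\tau<\rho^2/4$, some protocol would give a test between them with both error probabilities at most $0.1$. This is impossible. Since $\rho_i^2\ge\lambda_i^2/5$, the theorem follows. ∎

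**Proof of Theorem 4.** Put $\|a\|_*=\|a\|+\|a\|_1/\sqrt s$. A sample covariance $S$ of $M\ge s\log d$ rows satisfies, with probability $1-o(1)$,
$$|a^\top(S-\Sigma)a'|\le C\sqrt{s\log d/M}\;\|a\|_*\|a'\|_*\quad\text{for all }a,a'.\tag{3}$$
For $s$-sparse vectors this is a union bound over supports. In general, split each vector into groups of $s$ entries in decreasing order of magnitude. The Euclidean norms of the groups sum to at most $\|\cdot\|_*$.

Bernstein's inequality also gives $\|\widehat\Sigma\beta^*-\widehat g\|_\infty\le C\sqrt{\log d/N}$ for all targets. The analogous bound holds for $\widehat\Sigma_1,\widehat g_1$ when Step 1 uses them.

We show by induction that $\|\beta^{(t)}-\beta^*\|_*\le240v_t$. This is immediate for a zero initial value. At step $t\ge1$, the gradient of the smooth part of the objective at $\beta^*$ is
$$(\widehat\Sigma-\widetilde\Sigma)(\beta^{(t-1)}-\beta^*)+\widehat\Sigma\beta^*-\widehat g .$$
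Its inner product with any $\Delta$ is at most $v_t\|\Delta\|_*$ in absolute value. Also $\|\beta^*\|_1-\|\beta^*+\Delta\|_1\le2\sqrt s\|\Delta\|-\|\Delta\|_1$. So if $\beta^*+\Delta$ has objective value no larger than that of $\beta^*$, then
$$\tfrac12\Delta^\top\widetilde\Sigma\Delta\le5v_t\|\Delta\|-v_t\|\Delta\|_1/\sqrt s .$$
Hence $\|\Delta\|_*\le6\|\Delta\|$. By (3), the left side is then at least $\|\Delta\|^2/8$. Thus $\|\Delta\|_*\le240v_t$, which also shows that a minimizer exists. Step 1 is handled in the same way with $\widehat\Sigma_1$. Solving the recursion for $v_t$ proves the first claim.

For the second claim, put $q=s\log d/n$ and $\epsilon_t^2=q/k+q^{t+1}$. Let $w=\Theta\mathbf e_l$, $a=\theta^{(\tau)}-\theta^*$, $a'=w^{(\tau)}-w$ and $z=\widehat g-\widehat\Sigma\theta^*$. Expanding Step 3 gives
$$\check\theta_l-\theta_l^*=w^\top z+a'^\top z+(\mathbf e_l-\widehat\Sigma w)^\top a-a'^\top\widehat\Sigma a+\Delta w^\top(\widehat\Sigma-\widehat\Sigma_0)\Delta\theta .$$
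With probability $0.99$, the first term is $O(\sqrt{\log(2|\mathcal J|)/N})$ for all $l\in\mathcal J$. The next three terms are $O_\tau(\epsilon_\tau^2)$.

For the last term, use (3) for $\widehat\Sigma$. Use Bernstein's inequality for $\widehat\Sigma_0$, which is independent of the iterates. With probability $0.99$, this bounds it for all $l$ by a constant $C_\tau$ times
$$\epsilon_{\tau-1}^2\Big(\sqrt{\frac qk}+\sqrt{\frac{\log(2|\mathcal J|)}n}\Big)\le\epsilon_{\tau-1}^4+\frac qk+\frac{\log(2|\mathcal J|)}{n}.$$
Here $\epsilon_{\tau-1}^4\lesssim\epsilon_\tau^2$, and $k\log(2|\mathcal J|)\le n$ makes the last summand at most $\sqrt{\log(2|\mathcal J|)/N}$.

Finally, round each transmitted number to a multiple of $d^{-10}$. With probability $1-o(1)$ all data entries are at most $d$ in size, and then all transmitted numbers are at most $d^4$. Each costs $O(\log d)$ bits. The resulting $O(d^{-9})$ errors in the gradients and in the entries of $\widetilde\Sigma$ are absorbed by the bounds above. ∎

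## 2. Technical Lemmas

Throughout, we use the construction of Appendix A, fix a deterministic protocol, and put $\delta=1/(28T)$. A superscript $j$ on a vector, or a subscript $j$ on a matrix, selects the rows of machine $j$. All densities are with respect to $\gamma$.

Let $\Pi_t$ consist of the master's data $Z_1$ and all worker messages up to round $t$. The message $M_{j,t}$ of worker $j$ in round $t$ is a function of $(\Pi_{t-1},Z_j)$. Let $S_{j,t}$ be the set of values of $Z_j$ that would produce $M_{j,1},\dots,M_{j,t}$ in reply to $\Pi_0,\dots,\Pi_{t-1}$. This set is determined by $(\Pi_{t-1},M_{j,t})$. We use the usual rectangle property:

**(R)** Under each of $P_0,\dots,P_T$, given the $u$'s and $\Pi_t$, the arrays of different machines are independent. Those of worker $j$ have their original law conditioned on $Z_j\in S_{j,t}$.

Two quantities measure what is known about $\xi_t$ after round $t$. For the first, let
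$$\mathcal T_t=\sigma(\Pi_t,u_1,\dots,u_t,A^{(t+1)},B^{(t+1)}),\qquad 0\le t\le\tau .$$
By (R), under $P_t$ the vectors $\xi_t^1,\dots,\xi_t^k$ are independent given $\mathcal T_t$. Let $H_{t,j}$ be the relative entropy of the conditional law of $\xi_t^j$ with respect to $\gamma$, and put $H_t=\sum_jH_{t,j}$.

For the second, fix $1\le t\le\tau$ and a worker $i$. With $A_i^{(t)}$ and the data of machine $i$ outside block $t$ held fixed, the condition $Z_i\in S_{i,t}$ defines a set of values of $B_i^{(t)}$. Let $p_i$ be its Gaussian measure. Let $Y_i\in\mathbb R^{n\times rD}$ be the mean of a standard Gaussian matrix conditioned on that set. Put
$$F_{t,i}=\|Y_iu_t\|^2,\qquad F_t=\sum_{i\ge2}F_{t,i}.$$

Jensen's inequality gives $e^{\|Y_i\|_F^2}\le e^{\|Y_i\|_F^2/2}/p_i$, that is, $\|Y_i\|_F^2\le2\log(1/p_i)$. Given all variables other than $B_i^{(t)}$, the first $t$ messages of worker $i$ take at most $2^{tb}$ values, and $p_i$ is the probability of the realized value. So under each of $P_0,\dots,P_T$,
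$$\mathbb E\|Y_i\|_F^2\le2Tb .\tag{4}$$

The argument alternates between the two quantities. A small $H_{t-1}$ hides $u_t$, so the workers cannot align $Y_i$ with $u_t$, and $F_t$ is small. A small $F_t$ in turn makes $H_t$ small.

**Lemma 1 (one link per round).** If $c_1$ is small enough, the laws of $\Pi_\tau$ under $P_\tau$ and $P_{\tau+1}$ are within $1/4$ in total variation.

**Proof of Lemma 1.** Take $x=CT^3m_\Lambda$, with $C$ so large that $x\ge20n/\delta$ and the bound in Lemma 2(b) is at most $\delta x$. Put $\bar H_0=n/\delta$, $\bar H_t=3x$ for $t\ge1$, and $\pi_t=P_t(H_t>\bar H_t)$.

Apply Lemma 2 at level $t$ with $\bar H=\bar H_{t-1}$. Then $\kappa\le CT^2n$ if $t=1$, and $\kappa\le CT^4m_\Lambda$ if $t\ge2$. By (1) and the definition of $\lambda_t$, condition (5) holds for small $c_1$.

For $t\le\tau$, use $\mathbf 1\{F_t>x\}\le1-\omega+\omega F_t/x$. Lemma 2 gives $P_t(F_t>x)\le\pi_{t-1}+4\delta$. Lemma 3 then gives $\pi_0\le\delta$ and $\pi_t\le\pi_{t-1}+7\delta$.

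Finally, Lemma 2(a) with $t=T$ shows that every $E\in\sigma(\Pi_\tau)$ satisfies
$$P_T(E)\ge P_\tau(E)-(7\tau+4)\delta\ge P_\tau(E)-\tfrac14 .\qquad∎$$

The next lemma needs some truncations. For $\zeta,a\in\mathbb R^n$, let
$$\bar L_\alpha(\zeta,a)=L_\alpha(\zeta,a)\,\mathbf 1\{L_\alpha(\zeta,a)\le e^\Lambda\}.$$
Let $\mathcal K$ be the class of functions $a\mapsto\int\bar L_\alpha(\zeta,a)\,\nu(d\zeta)$, over all $\alpha\in(0,1)$ and all probability measures $\nu$. Its members take values in $[0,e^\Lambda]$ and have $\gamma$-integral at most one. For $G\in\mathcal K^k$ and $a\in\mathbb R^N$, write $G(a)=(G_j(a^j))_{j\le k}$.

For a vector $g$ with nonnegative entries, put
$$M(g)=\Big|\sum_j\log g_j\Big|\vee\max_j|\log g_j|,\qquad\chi_v(g)=1\wedge(v+1-M(g))_+,$$
with $\chi_v(g)=0$ if some entry is zero. On $[0,e^\Lambda]^k$ define
$$\varphi_0(g)=\chi_\Lambda(g)\prod_jg_j,\qquad\varphi_i(g)=\chi_{2\Lambda+2}(g_{-i})\prod_jg_j\quad(2\le i\le k),$$
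where $g_{-i}$ omits entry $i$. If $M(g)<\Lambda+1$, then $M(g_{-i})\le2\Lambda+2$. Hence $\chi_\Lambda(g)\le\chi_{2\Lambda+2}(g_{-i})$.

Each $\varphi$ is at most $Ce^{3\Lambda}$. Where its cutoff is nonzero, the entries that enter the cutoff are at least $e^{-2\Lambda-3}$. So each $\varphi$ is $Ce^{5\Lambda}$-Lipschitz in every coordinate.

**Lemma 2 (the next block is hidden).** Let $1\le t\le T$, and suppose $P_{t-1}(H_{t-1}>\bar H)\le\pi$. Put $\kappa=(2\bar H+5)/\delta$ if $t=1$, and $\kappa=(2\bar H+5k)/\delta$ otherwise. Assume
$$\frac{2\lambda_t^2}{r}(\kappa+2r\Lambda+n)\le10^{-4}\frac{\Lambda^2}{\log N}.\tag{5}$$
Then there is a random variable $\omega\in[0,1]$ such that:

(a) $\mathbb E_t[\omega\mathbf 1_E]\ge P_{t-1}(E)-\pi-3\delta$ for all $E\in\sigma(\Pi_{t-1})$;

(b) $\mathbb E_t[\omega F_t]\le CT^2m_\Lambda$, if $t\le\tau$.

**Proof of Lemma 2.** Write $A,B,u,\lambda,\xi$ for $A^{(t)},B^{(t)},u_t,\lambda_t,\xi_{t-1}$.

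*Step 1: bounded densities.* Work under $P_{t-1}$. Let $f_j^\circ$ be the density of $\xi^j$ given $\mathcal T_{t-1}$, and put $q_j=\lceil(\log f^\circ_j(\xi^j))_+\rceil$. Given $\mathcal T_{t-1}$ and $q_1,\dots,q_k$, the $\xi^j$ are still independent. Their densities $f_j$ satisfy
$$1\le\|f_j\|_\infty\le e^{q_j}/\mathrm{pr}(q_j),$$
where $\mathrm{pr}(q_j)$ is the conditional probability of the observed value of $q_j$. The density $f_j$ is determined by $\Pi_{t-1},u_1,\dots,u_{t-1},A_j,B_j$ and $q_j$.

Given $\mathcal T_{t-1}$, the mean of $q_j$ is at most $H_{t-1,j}+2$, because $z\log z\ge-1/e$. The entropy of a nonnegative integer variable is at most its mean plus one. So $\log\|f_j\|_\infty$ has conditional mean at most $2H_{t-1,j}+5$. If $t=1$, then $f_j\equiv1$ for every worker. In both cases Markov's inequality gives
$$P_{t-1}\Big(\prod_j\|f_j\|_\infty>e^\kappa\Big)\le\pi+\delta .\tag{6}$$

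*Step 2: one pool at a time.* Let $a_h\in\mathbb R^N$ be the column of $A$ chosen by $u$ in pool $h$. Put
$$\alpha_h^2=\frac{\lambda^2}{r-(h-1)\lambda^2}\le\frac{2\lambda^2}r,\qquad\beta_h^2=1-\alpha_h^2 .$$
Define $\zeta_0=\xi$ and $\zeta_h=(\zeta_{h-1}-\alpha_ha_h)/\beta_h$. Then $\prod_h\beta_h=\mu_t$ and $\xi=\lambda Au+\mu_t\zeta_r$. Moreover
$$L_{\alpha_h}(\zeta_{h-1},a_h)=\beta_h^{-N}\exp\{(\|\zeta_{h-1}\|^2-\|\zeta_h\|^2)/2\}.$$
The product over $h$ telescopes, so
$$\frac{dP_t}{dP_{t-1}}=\prod_{h=1}^r\prod_{j=1}^kL_{\alpha_h}(\zeta^j_{h-1},a_h^j).\tag{7}$$

Starting from $f_{j,0}=f_j$, define
$$G_{h,j}(a)=\int f_{j,h-1}(\zeta)\,\bar L_{\alpha_h}(\zeta,a)\,\gamma(d\zeta),$$
$$f_{j,h}(\zeta')=\frac{f_{j,h-1}(\zeta)\,\mathbf 1\{L_{\alpha_h}(\zeta,a_h^j)\le e^\Lambda\}}{G_{h,j}(a_h^j)},\qquad\text{where }\zeta=\alpha_ha_h^j+\beta_h\zeta' .$$
If the denominator vanishes, set $f_{j,h}\equiv1$. The substitution turns $L_{\alpha_h}(\zeta,a_h^j)\gamma(d\zeta)$ into $\gamma(d\zeta')$. Hence every $f_{j,h}$ is a probability density, and by induction
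$$\int f_j(\xi^j)\prod_h\bar L_{\alpha_h}(\zeta_{h-1}^j,a_h^j)\,\gamma(d\xi^j)=\prod_hG_{h,j}(a_h^j).\tag{8}$$
The tuple $G_h=(G_{h,j})_j\in\mathcal K^k$ depends on $u$ only through the choices in pools $1,\dots,h-1$.

Let $\mathcal R$ be the event of Lemma 5, which depends only on $A$, and let $\eta=N^{-1/8}/s$. Define
$$\omega=\mathbf 1_{\mathcal R}\prod_h\Big[\chi_\Lambda(G_h(a_h))\prod_j\mathbf 1\{L_{\alpha_h}(\zeta_{h-1}^j,a_h^j)\le e^\Lambda\}\Big].$$

*Step 3: proof of (a).* Under $P_{t-1}$, the vector $u$ is independent of $\xi$, $\mathcal T_{t-1}$ and the $q_j$. Write $\operatorname{avg}_u$ for the average over its $D^r$ values. By (7) and (8),
$$\mathbb E_t[\omega\mathbf 1_E]=\mathbb E_{t-1}\Big[\mathbf 1_E\mathbf 1_{\mathcal R}\operatorname{avg}_u\prod_h\varphi_0(G_h(a_h))\Big].$$

Suppose that $\mathcal R$ holds and $\prod_j\|f_j\|_\infty\le e^\kappa$. Fix choices in the first $h-1$ pools for which the first $h-1$ factors are nonzero. At each of these steps the product of the $k$ denominators was at least $e^{-\Lambda-1}$. So
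$$\prod_j\|f_{j,h-1}\|_\infty\le e^{\kappa+2r\Lambda}.$$
By (5) and Lemma 4, $\int\varphi_0(G_h)\,d\gamma\ge1-N^{-2}$. On $\mathcal R$, the average of the $h$th factor over pool $h$ is therefore at least $1-2\eta$.

Averaging over pools $r,r-1,\dots,1$ in turn gives a total of at least $(1-2\eta)^r$. This is at least $1-\delta$, because $r\eta\le N^{-1/8}/T$. Now (6) and $P_{t-1}(\mathcal R^c)\le\delta$ prove (a).

*Step 4: proof of (b).* Fix a worker $i$. Define $\omega_i\ge\omega$ by replacing each $\chi_\Lambda(g)$ in $\omega$ by $\chi_{2\Lambda+2}(g_{-i})$. Then $\omega_i$ does not involve $f_i$. Let $\mathcal H$ be the $\sigma$-field generated by

- $\Pi_{t-1}$, $M_{i,t}$, $u_1,\dots,u_{t-1}$ and $A$;
- $B_j$ and $q_j$ for all $j\ne i$;
- all arrays of machine $i$ other than $B_i$.

The round-$t$ messages of the other workers are not included. Both $Y_i$ and $\xi^i$ are $\mathcal H$-measurable. By (R), under $P_{t-1}$ and given $\mathcal H$, the variables $u$, $B_i$ and $\xi^j$ ($j\ne i$) are independent. Moreover $u$ is uniform, $\xi^j$ has density $f_j$, and $\mathbb E_{t-1}[B_i\mid\mathcal H]=Y_i$.

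Let $G'_h\in\mathcal K^k$ be $G_h$ with entry $i$ replaced by $\bar L_{\alpha_h}(\zeta^i_{h-1},\cdot)$. It is determined by $\mathcal H$ and the choices in the first $h-1$ pools. By (7), and by (8) for $j\neq i$,
$$\mathbb E_t[\omega_iF_{t,i}]=\mathbb E_{t-1}\Big[\mathbf 1_{\mathcal R}\operatorname{avg}_u\|Y_iu\|^2\prod_h\varphi_i(G'_h(a_h))\Big].\tag{9}$$

Let $a_{hl}$, $B_{hl}$ and $Y_{hl}$ be column $l$ of pool $h$ in $A$, $B_i$ and $Y_i$. Given the earlier choices, put $w_l=\varphi_i(G_h'(a_{hl}))/D$. Then $w_l\le Ce^{3\Lambda}/D$. Since $\int\varphi_i(G_h')\,d\gamma\le1$, we have $\sum_lw_l\le1+\eta$ on $\mathcal R$. The weights are $\mathcal H$-measurable, so
$$\Big\|\sum_lw_lY_{hl}\Big\|=\Big\|\mathbb E_{t-1}\Big[\sum_lw_lB_{hl}\Bigm|\mathcal H\Big]\Big\|\le\Delta_h,$$
where
$$\Delta_h=\mathbb E_{t-1}\Big[\sup_{G\in\mathcal K^k}\Big\|\frac1D\sum_l\varphi_i(G(a_{hl}))B_{hl}\Big\|\Bigm|\mathcal H\Big].$$
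Unconditionally, $B_i$ is standard Gaussian and independent of $A$. Lemma 5(a), applied to each of its $n$ rows, gives $\mathbb E_{t-1}\Delta_h^2\le CnN^{-1/2}s^{-2}$.

Now fix $\mathcal H$, with $\mathcal R$ holding, and run the following process. At step $h$ it chooses column $l$ with probability $w_l/(1+\eta)$ and sets $V_h=Y_{hl}$. With the remaining probability it stops, and $V_h$ and all later terms are zero. The average in (9) is at most
$$\frac{(1+\eta)^r}{r}\,\mathbb E\Big\|\sum_hV_h\Big\|^2 .$$
Split $\sum_hV_h$ into a martingale and a sum of conditional means, the $h$th of which has norm at most $\Delta_h$. This gives
$$\mathbb E\Big\|\sum_hV_h\Big\|^2\le2\sum_h\mathbb E\|V_h\|^2+2r\sum_h\Delta_h^2\le\frac{Ce^{3\Lambda}}{D}\|Y_i\|_F^2+2r\sum_h\Delta_h^2 .$$
Use $(1+\eta)^r\le e$, (4) and (1), and sum over $i$:
$$\mathbb E_t[\omega F_t]\le Ce^{3\Lambda}T^2\frac{kb}{d}+C\frac{r\sqrt N}{s^2}\le CT^2m_\Lambda .$$
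The last step uses $\sqrt N\le n+k\le m_\Lambda$. ∎

**Lemma 3 (from Fisher information to entropy).** We have $P_0(H_0>n/\delta)\le\delta$. For $1\le t\le\tau$ and $x\ge20n/\delta$,
$$P_t(H_t>3x)\le P_t(F_t>x)+3\delta .$$

**Proof of Lemma 3.** Work under $P_t$, in the independent Gaussian coordinates listed after (2). The vector $\xi_t$ enters the data only through $\mu_t\xi_t+B^{(t)}u_t$, or through $\xi_0+\xi'$ when $t=0$. So $\mathbb E_tH_{t,1}$, which is the mutual information between $\xi_t^1$ and $Z_1$ given the $u$'s, is at most $\frac n2\log2$. Therefore $P_t(H_{t,1}>n/\delta)\le\delta$. Since $H_0=H_{0,1}$, the first claim follows.

Let $t\ge1$, fix a worker $i$, and fix the value of $\mathcal T_t$, which determines $S_{i,t}$. View $p_i$ as a function of $\xi_t^i$ and the other coordinates of machine $i$. Changing $\xi^i_t$ by $z$ changes $A_i^{(t)}$ by $\mu_tzu_t^\top$ and leaves the other blocks unchanged. Differentiating the Gaussian density of $B_i^{(t)}$ gives
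$$\nabla_{\xi_t^i}\,p_i=\mu_t\,p_i\,Y_iu_t ,$$
and this gradient is bounded.

By (R), the conditional density $f$ of $\xi_t^i$ is proportional to the average of $p_i$ over the other coordinates not fixed by $\mathcal T_t$. Hence
$$\nabla\log f(\xi^i_t)=\mu_t\,\mathbb E_t[Y_iu_t\mid\xi_t^i,\mathcal T_t].$$
The logarithmic Sobolev inequality of Gross (1975) states that $\int f\log f\,d\gamma\le\frac12\int\|\nabla\log f\|^2f\,d\gamma$. With Jensen's inequality it yields
$$H_{t,i}\le\tfrac12\,\mathbb E_t[F_{t,i}\mid\mathcal T_t].\tag{10}$$

Put $F'=\sum_{i\ge2}(F_{t,i}\wedge10n)$. The vector $Y_iu_t$ is a conditional mean of $B_i^{(t)}u_t\sim\mathcal N(0,I_n)$. So
$$\mathbb E_t(F_t-F')\le k\,\mathbb E(\chi_n^2-10n)_+\le4ke^{-2n}\le1 .$$
Thus $\mathbb E_t[F_t-F'\mid\mathcal T_t]\le1/\delta$, except with probability $\delta$.

Given $\mathcal T_t$, the terms of $F'$ are independent and lie in $[0,10n]$. If $\mathbb E_t[F'\mid\mathcal T_t]\ge2x$, Chebyshev's inequality gives $P_t(F'\le x\mid\mathcal T_t)\le20n/x\le\delta$. Therefore
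$$P_t\big(\mathbb E_t[F'\mid\mathcal T_t]\ge2x\big)\le P_t(F_t>x)+\delta .$$
Outside the three exceptional events, (10) gives $H_t\le n/\delta+x+1/(2\delta)\le3x$. ∎

**Lemma 4 (truncation loses little mass).** Let $f_1,\dots,f_k$ be probability densities on $\mathbb R^n$ with $\prod_j\|f_j\|_\infty\le e^{\kappa'}$. Suppose $\alpha^2(\kappa'+n)\le10^{-4}\Lambda^2/\log N$, and put $G_j=\int f_j(\zeta)\bar L_\alpha(\zeta,\cdot)\,\gamma(d\zeta)$. Then $\int\varphi_0(G)\,d\gamma\ge1-N^{-2}$.

**Proof of Lemma 4.** Define $U_j\ge G_j$ by using $L_\alpha$ in place of $\bar L_\alpha$. Put $U=\prod_jU_j$ and $f=\prod_jf_j$, and let $Q$ be the probability measure $U\,d\gamma$. Put $p=20\log N/\Lambda$. Then $p^2\alpha^2(\kappa'+n)\le0.04\log N$. Since $n\ge\log N$, also $p^2\alpha^2\le0.04$.

The function $U$ is the image of $f$ under the Ornstein–Uhlenbeck operator with correlation $\alpha$. The hypercontractive inequality of Nelson (1973) and its reverse by Borell (1982) state that
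$$\|U\|_{L^{1+p}(\gamma)}\le\|f\|_{L^{1+\alpha^2p}(\gamma)},\qquad\|U\|_{L^{1-p}(\gamma)}\ge\|f\|_{L^{1-\alpha^2p}(\gamma)} .$$
Since $f\le e^{\kappa'}$ and $\int f\,d\gamma=1$, they give $\int U^{1\pm p}d\gamma\le e^{2\kappa'\alpha^2p^2}\le N$. By Markov's inequality,
$$Q(|\log U|>\Lambda/2)\le2N^{-9}.$$
The same bound holds for each $U_j$.

Next, $L_\alpha(\zeta,a)\le\beta^{-n}e^{\alpha\langle\zeta,a\rangle/\beta^2}$. So
$$\int L_\alpha(\zeta,a)^{1+p}\,\gamma(da)\le\exp(2pn\alpha^2+4p^2\alpha^2\|\zeta\|^2).$$
Also $\int f_j\,e^{\|\zeta\|^2/4}d\gamma\le e^{\kappa'+n}$. As $16p^2\alpha^2\le1$, Jensen's inequality gives
$$\int(U_j-G_j)\,d\gamma\le e^{-p\Lambda}\exp\{18p^2\alpha^2(\kappa'+n)\}\le N^{-19}.$$
Hence $\int(U-\prod_jG_j)\,d\gamma\le N^{-18}$, and $Q(\prod_jG_j<e^{-1/2}U)\le3N^{-18}$.

If $\prod_jG_j\ge e^{-1/2}U$, then $G_j\ge e^{-1/2}U_j$ for every $j$. So $M(G)\le\Lambda/2+1/2\le\Lambda$ outside a set of $Q$-measure at most $7N^{-8}$. It follows that $\int\varphi_0(G)\,d\gamma\ge1-7N^{-8}-N^{-18}$. ∎

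**Lemma 5 (uniform law for products).** Let $a_{h1},\dots,a_{hD}$ be the columns in pool $h$ of $A^{(t)}$, which are i.i.d. $\mathcal N(0,I_N)$ under $P_{t-1}$. Let $\varphi$ be one of $\varphi_0,\varphi_2,\dots,\varphi_k$.

(a) If $z_1,\dots,z_D$ are i.i.d. $\mathcal N(0,1)$ and independent of these columns, then
$$\mathbb E\sup_{G\in\mathcal K^k}\Big|\frac1D\sum_lz_l\,\varphi(G(a_{hl}))\Big|^2\le\frac{C}{s^2\sqrt N}.$$

(b) Let $\mathcal R$ be the event that, for all $h$, all $\varphi$ and all $G\in\mathcal K^k$,
$$\Big|\frac1D\sum_l\varphi(G(a_{hl}))-\int\varphi(G)\,d\gamma\Big|\le\eta=\frac{N^{-1/8}}s .$$
Then $P_{t-1}(\mathcal R^c)\le\delta$.

**Proof of Lemma 5.** We use standard inequalities for Gaussian and empirical processes (Vershynin, 2018). Condition on the columns. We have
$$\bar L_\alpha=\int_0^{e^\Lambda}\big(\mathbf 1\{L_\alpha>v\}-\mathbf 1\{L_\alpha>e^\Lambda\}\big)\,dv .$$
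Each set $\{a:L_\alpha(\zeta,a)>v\}$ is a Euclidean ball or is empty, and balls in $\mathbb R^n$ have VC dimension $n+1$. Taking mixtures does not increase the supremum of a linear functional. So Dudley's bound gives, for each $j$,
$$\mathbb E\sup_{G_j\in\mathcal K}\frac1D\sum_lz_lG_j(a^j_{hl})\le Ce^\Lambda\sqrt{n/D}.$$

The Lipschitz bound gives $|\varphi(g)-\varphi(g')|^2\le Ce^{10\Lambda}k\sum_j(g_j-g_j')^2$. Apply the Sudakov–Fernique inequality to compare $\sum_lz_l\varphi(G(a_{hl}))$ with $Ce^{5\Lambda}\sqrt k\sum_{l,j}z_{lj}G_j(a_{hl}^j)$, where the $z_{lj}$ are i.i.d. $\mathcal N(0,1)$. The supremum of the second process splits over $j$. Using $e^{6\Lambda}\le N^{1/4}$ and (1),
$$\mathbb E\sup_{G}\frac1D\sum_lz_l\,\varphi(G(a_{hl}))\le Ce^{6\Lambda}k^{3/2}\sqrt{n/D}\le\frac{CN^{-1/4}}{s}.$$
This process is symmetric, and its variances are at most $Ce^{6\Lambda}/D$. Gaussian concentration now gives (a).

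By symmetrization and (a), the supremum over $G$ in (b) has mean at most $CN^{-1/4}/s\le\eta/2$. Changing one column changes it by at most $Ce^{3\Lambda}/D$. The bounded differences inequality and a union bound give
$$P_{t-1}(\mathcal R^c)\le rk\exp(-cD\eta^2e^{-6\Lambda})\le N^2\exp(-cN^{3/2})\le\delta .\qquad∎$$
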